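\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GU}{GU}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\QQ}{\mathbf Q}\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\ZZ}{\mathbf Z}\newcommand{\RR}{\mathbf R}\newcommand{\CC}{\mathbf C}
\newcommand{\Ad}{\mathbf A}\newcommand{\Af}{\mathbf A_{\mathrm f}}
\newcommand{\tG}{\widetilde G}\newcommand{\tX}{\widetilde{\mathcal X}}
\newcommand{\cV}{\mathcal V}\newcommand{\cD}{\mathcal D}\newcommand{\cP}{\mathcal P}
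\newcommand{\cH}{\mathcal H}\newcommand{\fh}{\mathfrak h}
\newcommand{\ee}{\mathbf e}\newcommand{\db}{\bar\partial}

\title{Algebraicity of all critical $L$-values for $\GSp_4\times\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the critical values of the degree 8 $L$-function of a Siegel cusp form and an elliptic cusp form are algebraic multiples of explicit periods, in the two ranges of weights where this was known only in part. No condition is imposed on the levels or the central characters. Central values are included, and so are Siegel forms of non-cohomological weight. Together with the known third range, this proves the algebraicity conjecture stated by Loeffler and Rivero. The new tool is a Klingen Eisenstein class in the coherent $H^3$ of the Shimura variety of $\GU(2,2)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
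\tableofcontents

\section{Introduction}

\subsection{Critical $L$-values for $\GSp_4\times\GL_2$}

Let $\pi$ be a unitary cuspidal representation of $\GSp_4$ over $\QQ$, generated by a holomorphic Siegel modular form of weight $(k_1,k_2)$ with $k_1\ge k_2\ge2$. Let $\sigma$ be the unitary cuspidal representation of $\GL_2$ generated by a normalised newform $h$ of weight $\ell$. As in \cite{LR} we leave aside the CAP representations, whose $L$-functions come from smaller groups. So $\pi$ is of general or Yoshida type in Arthur's classification \cite{GT}, and it transfers to $\GL_4$. We write $L(\pi\times\sigma,s)$ for the finite part of the Rankin--Selberg $L$-function, with centre $s=\frac12$.

Put $w=k_1+k_2+\ell-4$. The critical points are the $s\in-\frac w2+\ZZ$ satisfying one of the three inequalities below. The table also defines an integer $m$.
\[
\begin{array}{c|l|l}
\text{Region}&\text{Range of $s$}&m\\ \hline
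(A)&|2s-1|\le \ell-(k_1+k_2-1)&2k_1+2k_2-6\\
(D)&|2s-1|\le\min\bigl(k_1+k_2-3-\ell,\ \ell-(k_1-k_2+3)\bigr)&k_1+k_2+\ell-4\\
(F)&|2s-1|\le k_1-k_2+1-\ell&2k_2+2\ell-6
\end{array}
\]
The following consequence of Deligne's conjecture is \cite[Conjecture 1.1]{LR}.

\begin{conjecture}\label{conj}
There is a period $\Omega(\pi\times\sigma)\in\CC^\times$, unchanged modulo $\Qb^\times$ when $\sigma$ is twisted by a Dirichlet character, such that for every critical point $-\frac w2+j$ we have
\[
L(\pi\times\sigma,-\tfrac w2+j)\in(2\pi i)^{4j-m}\,\Omega(\pi\times\sigma)\cdot\Qb .
\]
\end{conjecture}

\subsection{Known results}

\subsubsection{Case $(F)$} This case is settled, by the coherent cohomology method of \cite{LPSZ}; see \cite[\S1.3.1]{LR}.

\subsubsection{Case $(D)$} Furusawa \cite{Fur}, B\"ocherer--Heim \cite{BH}, Pitale--Schmidt \cite{PS} and Saha \cite{Saha} treat scalar weights and special levels. Morimoto \cite{Mor} allows vector weights and all levels, but must stay away from the centre. When his range of $s$ is non-empty, it can be enlarged using the theorem of Harder--Raghuram \cite{HR} on ratios of critical values. Loeffler--Rivero \cite{LR} obtain all critical values, provided that $\ell\le k_1$ and that a local condition holds at the primes where $\sigma$ is supercuspidal. Chen \cite{Ch1} also studies the range $\ell\le k_1$, over totally real fields. Liu \cite{Liu} interpolates the values in region $(D)$ $p$-adically, up to an archimedean integral which is evaluated there for $k_1=k_2=\ell$.

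\subsubsection{Case $(A)$} Furusawa--Morimoto \cite{FM} obtain results for representations of definite orthogonal groups, and Chen \cite{Ch2} extends these to self-dual representations of $\GL_n$. Both impose regularity conditions on the weights. Both also need $\pi$ to be cohomological, which excludes $k_2=2$.

\subsection{Our results}

Let $F$ be a non-zero holomorphic form in $\pi$ with algebraic Fourier coefficients. Petersson norms are taken for the measures $y^{-2}dx\,dy$ and $(\det Y)^{-3}dX\,dY$, and are not divided by the volume.

\begin{theorem}\label{main}
Conjecture \ref{conj} holds throughout regions $(A)$ and $(D)$, with
\[
\Omega(\pi\times\sigma)=\begin{cases}\langle h,h\rangle^2&\text{in case }(A),\\ \langle F,F\rangle\,\langle h,h\rangle&\text{in case }(D).\end{cases}
\]
\end{theorem}

Combining this with case $(F)$, which we do not reprove, we obtain:

\begin{corollary}
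Conjecture \ref{conj} is true.
\end{corollary}

In case $(D)$ the theorem removes both hypotheses of the main theorem of \cite{LR}. In case $(A)$ it includes the boundary $\ell=k_1+k_2-1$, where only the central value is critical. It also includes $k_2=2$, for which we know of no earlier result when $\pi$ is of general type. For example, if an abelian surface $A/\QQ$ corresponds to a representation $\pi$ of weight $(2,2)$, and $\ell\ge3$, then
\[
L(A\times h,j)\in(2\pi i)^{4j-2}\langle h,h\rangle^2\cdot\Qb\qquad(2\le j\le\ell-1).
\]
Like the conjecture, our results are statements over $\Qb$. We do not prove $\operatorname{Aut}(\CC)$-equivariance.

We use Furusawa's integral, which pairs a form in $\pi$ with a Klingen Eisenstein series on $\GU(2,2)$ induced from $\sigma$. In region $(D)$ this series is taken to be holomorphic, as in earlier work. In region $(A)$ we use instead an Eisenstein series which defines a class in coherent $H^3$. We show that this class is $\langle h,h\rangle$ times an algebraic class, even on the unitary axis. The second factor $\langle h,h\rangle$ comes from the denominator of Furusawa's formula. The representation $\pi$ enters only through a holomorphic form, which is why $k_2=2$ causes no difficulty.

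\begin{remark}
Let $k_2\ge4$, and choose $\sigma$ of weight $k_1$ with no supercuspidal component. There is then a critical point $s\ge1$, where the $L$-value is non-zero. Comparing Theorem \ref{main} with \cite{LR} shows that the Whittaker period $\Omega^{(1)}(\pi)$ of that paper lies in $\Qb^\times\langle F,F\rangle$. This was observed there for $k_2>6$.
\end{remark}

\subsection{Connection with other works}

The idea of proving that an Eisenstein class is rational from its constant term, after separating it from interior classes by Hecke operators, is due to Harder and to Harris \cite{Har84}. For higher coherent cohomology, in the range of convergence, see Harris--Zucker \cite{HZ}. The operator of \S\ref{sec:pairing} belongs to the family studied by Ibukiyama \cite{Ibu} and Kobayashi--Pevzner \cite{KP}. In \S\ref{sec:arch} we tensor with a finite-dimensional representation to compare archimedean integrals, an idea used for $\GL_n$ by Li--Liu--Sun \cite{LLS}. We rely on the endoscopic classifications for $\GSp_4$ \cite{GT} and for $U(2,2)$ \cite{Mok}.

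\section{The groups $G$ and $\tG$ and their Shimura varieties}

We write $a\sim b$ if $a\in\Qb^\times b$, and $\ee(x)=e^{2\pi ix}$. We put $r=k_1-k_2$ and $\kappa=\chi_\pi\chi_\sigma$, the product of the central characters.

\subsection{Groups and parabolics}

Let $K\subset\CC$ be an imaginary quadratic field. Let $\tG=\GU(2,2)$ be the group of $g\in\GL_4(K)$ with $g^*Jg=\nu(g)J$, where $J=\left(\begin{smallmatrix}0&1_2\\-1_2&0\end{smallmatrix}\right)$. Its subgroup of rational matrices is $G=\GSp_4$. A superscript $+$ means $\nu>0$.

Let $P=MN\subset\tG$ be the stabiliser of the line through the first basis vector. The Levi subgroup $M$ is the product of the torus of elements $m_1(\zeta)=\diag(\zeta,1,\bar\zeta^{-1},1)$ and a copy of $\GU(1,1)=K^\times\GL_2$. The latter acts on the second and fourth coordinates, and multiplies the third by $\nu$. Extend the character $|\zeta\bar\zeta/\nu|$ of $P(\Ad)$ to a function $\Delta$ on $\tG(\Ad)$ by the Iwasawa decomposition. The modulus character of $P$ is $\Delta^3$.

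The group $\tG(\RR)^+$ acts on
\[
\cH=\{Z\in M_2(\CC):Y=(Z-Z^*)/2i>0\}.
\]
The Siegel space $\fh\subset\cH$ is the zero set of $z=Z_{12}-Z_{21}$. We put $\tau=Z_{22}$. The archimedean part of $\Delta$ is the function $\det Y/Y_{22}$ on $\cH$.

\subsection{Representations}

For $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in U(2,2)$ put $\mu_1=CZ+D$ and $\mu_2=\bar C\,{}^tZ+\bar D$. Let $V(k,q)$ be the space of polynomials in two column vectors $x,y\in\CC^2$, homogeneous of degree $q+r$ in $x$ and $q$ in $y$. On $V(k,q)$-valued functions we set
\[
(f|g)(Z;x,y)=(\det\mu_1)^{-k}f(gZ;\mu_1x,\mu_2y),
\]
and we let positive scalars act trivially. This extends to differential forms by pullback. In the same way, polynomials of degree $r'$ in $x$ alone define a weight $W(k,r')$ for $G$. Siegel forms of weight $(k_1,k_2)$ take values in $W(k_1,r)$.

For $g\in\Sp_4(\RR)$ we have $z(gZ)=z(Z)/\det\mu_1$, and $\mu_1=\mu_2$ on $\fh$. By the Clebsch--Gordan formula,
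\begin{equation}\label{CG}
V(k,q)|_\fh=\bigoplus_{j=0}^qW(k-q+j,r+2j).
\end{equation}
The projection to $j=0$ is $\Box^q$, where $\Box=\partial_{x_1}\partial_{y_2}-\partial_{x_2}\partial_{y_1}$. In the usual coordinates for $\mathfrak{sl}_4=\mathfrak{so}_6$ and $\mathfrak{sp}_4=\mathfrak{so}_5$, holomorphic functions of weights $V(k,q)$ and $W(k,r')$ have infinitesimal characters
\begin{equation}\label{infchar}
\bigl(q+\tfrac r2+2-k,\ q+\tfrac r2+1,\ \tfrac r2\bigr)\qquad\text{and}\qquad\bigl(\tfrac{r'+3}2-k,\ \tfrac{r'+1}2\bigr).
\end{equation}

\subsection{Cohomology}\label{sec:coh}

Fix a neat level. Let $\tX$ and $\mathcal X$ be smooth projective toroidal compactifications, over $\Qb$, of the Shimura varieties of $\tG$ and $G$. We choose them so that the natural map extends to $\iota:\mathcal X\to\tX$ \cite{Har89}, and we write $\partial$ for either boundary divisor.

A weight $V$ defines a canonical extension $\cV$. In each boundary chart, the sections that are constant in $Z$ form a frame of $\cV$. We use the $\Qb$-structure for which these frames are rational at the zero-dimensional strata. The local coordinates $\ee(\tr TZ)$ are rational there too \cite{Lan}. So a section is \emph{algebraic}, meaning defined over $\Qb$, exactly when its Fourier coefficients are algebraic.

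We need two results of Harris \cite[\S\S2--5]{Har90}.
\begin{enumerate}
\item The cohomology of $\cV$, resp.\ $\cV(-\partial)$, is computed by the Dolbeault complex of slowly increasing, resp.\ rapidly decreasing, forms. Serre duality is given by integration.
\item Every class in the image $H^d_!(\cV)$ of $H^d(\cV(-\partial))\to H^d(\cV)$ is represented by a harmonic square-integrable automorphic form.
\end{enumerate}
In dimension $e$, the algebraic top form is $(2\pi i)^edZ$ and the trace map is $\pm(2\pi i)^{-e}\int$. Hence Serre duality is integration against $dZ$, with no power of $2\pi i$.

\subsection{Bessel periods}

For $\alpha\in K\smallsetminus\QQ$ put
\[
v=\begin{pmatrix}\alpha\\1\end{pmatrix},\qquad T=\operatorname{Re}(\bar v\,{}^tv),\qquad Q=(x_1-\bar\alpha x_2)^r .
\]
Then $\tr TZ={}^tvZ\bar v$ on $\fh$. Embed $K^\times$ in $G$ by $\zeta\mapsto\diag(A,\det A\cdot{}^tA^{-1})$, where ${}^tvA=\zeta\,{}^tv$. Let $R$ be the product of this torus and the Siegel unipotent radical. A Hecke character $\Lambda$ of $K$ and the matrix $T$ define a character of $R(\Ad)$, and hence a Bessel function $B_\varphi$ for each cusp form $\varphi$. We normalise Haar measures so that compact open subgroups at the finite places, and compact groups at infinity, have algebraic volume. On $\fh$ we use $(\det Y)^{-3}dX\,dY$.

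\begin{lemma}\label{bessel}
Let $S_0$ be a finite set of primes at which $\pi$ is generic. There exist a field $K$ split at $S_0$, an element $\alpha$, an algebraic holomorphic form $\varphi\in\pi$, and a unitary character $\Lambda$ extending $\chi_\pi$ with $\Lambda_\infty(\zeta)=(\zeta/|\zeta|)^{-r}$, with the following property. The restriction of $B_\varphi$ to $G(\RR)^+$ corresponds to a $\Qb^\times$-multiple of the function $Q\,\ee(\tr TZ)$.
\end{lemma}

\begin{proof}
For any positive definite $T$, let $v$ and $\bar v$ be the zeros of $T_{22}x_1^2-2T_{12}x_1x_2+T_{11}x_2^2$ with $x_2=1$. The linear form $Q'\mapsto T_{22}^r\bigl(Q'(v)+Q'(\bar v)\bigr)$ on $W(k_1,r)$ is a non-zero polynomial in $T$. So it is the symbol of a differential operator $\mathcal R\neq0$ with constant coefficients.

At $p\in S_0$, the generic representation $\pi_p$ has a Bessel functional for a split form $T_p$ \cite{RS}. Choose a compact open neighbourhood $U_p$ of $T_p$ consisting of split forms. Take a holomorphic vector, and integrate it over the Siegel unipotent radical against the Fourier transform of the characteristic function of $\prod U_p$. For a suitable vector this gives $\varphi\ne0$. Its Fourier coefficients $\varphi_T(g)$, for $g\in G(\Af^{S_0})$, vanish unless $T\in\prod U_p$.

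Since $k_2\ge2$, the generalised Verma module of weight $(k_1,k_2)$ is irreducible \cite[\S2]{PSS}. Hence $g\mapsto\mathcal R(\varphi|g)(i1_2)$ defines a non-zero vector of $\pi$. By weak approximation it does not vanish identically on $G(\Af^{S_0})$. Therefore $\varphi_T(g)(v)\ne0$ for some $g$, some $T\in\prod U_p$, and one of the two zeros $v$.

After translating $\varphi$ we may assume $g=1$ and $T_{22}=1$. By linearity we may assume that $\varphi$ is algebraic. Now expand $\zeta\mapsto\varphi_T(\zeta)(v)$ in characters of the torus, and choose a non-zero component $\Lambda$. Evaluation at $v$ detects the line $\CC Q$, on which $\CC^\times$ acts by $(\zeta/|\zeta|)^{-r}$. The period is a finite sum of algebraic numbers.
\end{proof}

\section{A pairing on coherent cohomology}\label{sec:pairing}

\subsection{Choosing the parameters}

Until \S\ref{sec:concl} we fix a critical point $s=\frac12+t$ with $t\ge0$, in region $(A)$ or $(D)$. Put
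\[
a=\tfrac{k_1+k_2-3}2,\qquad b=\tfrac{r+1}2,\qquad c=\tfrac{\ell-1}2,
\]
and define
\[
\begin{array}{c|cccccc}
&d&k&q&n&k'&\lambda\\ \hline
(D)&0&\ell&c-\frac r2-1-t&a-c-\frac12-t&k_1&(-c-t,\ c-t,\ \frac r2)\\[2pt]
(A)&3&1+2t&c-\frac r2-1+t&c-a-\frac12-t&3-k_2&(c-t,\ c+t,\ \frac r2)
\end{array}
\]
Since $s$ is critical, $q$ and $n$ are non-negative integers. In both cases
\begin{equation}\label{ineq}
k'=k-q+n,\qquad t\le c-\tfrac r2-1 .
\end{equation}
Let $V=V(k,q)$ and $W=W(k',r)$. By \eqref{infchar} their infinitesimal characters are $\lambda$ and $(\pm a,b)$.

\subsection{A differential operator}

\begin{proposition}\label{diffop}
There is a $G(\RR)^+$-equivariant operator $\cD_0$, from $V$-valued functions on $\cH$ to $W$-valued functions on $\fh$, such that $\cD_0(z^nf)=\Box^qf|_\fh$. It is a homogeneous holomorphic differential operator of order $n$ with constant rational coefficients, followed by restriction.
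\end{proposition}

\begin{proof}
Filter holomorphic functions by their order of vanishing $e$ along $\fh$. By \eqref{CG} and \eqref{infchar}, the $e$-th graded piece is a sum of $\mathfrak{sp}_4$-modules with infinitesimal characters $(\lambda_1-\frac12-e,\ b+j)$, for $0\le j\le q$. The term $(e,j)=(n,0)$ has weight $W$.

For $e<n$, none of these characters is Weyl-conjugate to $(a,b)$. Indeed, in case $(A)$ the first entry exceeds $a$. In case $(D)$ both entries have absolute value less than $a$.

So there is a rational element $\Theta$ of the centre of $U(\mathfrak{sp}_4)$ which acts as $1$ on weight $W$ and sends every function to a multiple of $z^n$. Put $\cD_0f=\Box^q(z^{-n}\Theta f)|_\fh$. This is an equivariant differential operator. Its coefficients are constant because it commutes with translations, and it is homogeneous of order $n$ because it commutes with dilations.
\end{proof}

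We put $\cD=(2\pi i)^{-n}\cD_0$. It acts on a $(0,d)$-form by differentiating the coefficients and pulling back to $\fh$, and it commutes with $\db$.

\subsection{The pairing}

In case $(D)$, let $\varphi$ be an algebraic holomorphic form in $\pi^\vee$. For a holomorphic modular form $E$ of weight $V$, let $\cP(E,\varphi)$ be the Petersson product $\langle\cD E,\varphi\rangle$.

In case $(A)$, let $\varphi$ be an algebraic holomorphic form in $\pi$. There is a natural pairing from $W(k_1,r)\times W$ to the weight $\det^3$ of the canonical bundle. For a slowly increasing $\db$-closed $(0,3)$-form $E$ of weight $V$, put
\[
\cP(E,\varphi)=\int_{\mathcal X(\CC)}\langle\varphi,\cD E\rangle\wedge dZ .
\]

\begin{proposition}\label{pairing}
In case $(D)$, if $E$ is algebraic then $\cP(E,\varphi)\in\Qb\langle F,F\rangle$. In case $(A)$, $\cP(-,\varphi)$ is a $\Qb$-rational linear form on $H^3(\tX,\cV)$.
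\end{proposition}

\begin{proof}
In the boundary charts, $\cD$ is a logarithmic differential operator. So it defines a map of sheaves $\iota^{-1}\cV\to\mathcal W$, which is a morphism of algebraic vector bundles on logarithmic jets by GAGA. It is defined over $\Qb$, since it preserves algebraicity of expansions at the zero-dimensional strata. In case $(A)$, $\cP$ is the induced map on $H^3$ followed by Serre duality against $\varphi$.

In case $(D)$, $\cD E$ is an algebraic Siegel modular form. Since $\pi$ is not CAP and has multiplicity one \cite{GT}, the representation $\pi_{\mathrm f}^\vee$ occurs exactly once in the space of all modular forms of this weight. The equivariant projection onto it is therefore defined over $\Qb$. Finally, the invariant Hermitian form on $\pi^\vee_{\mathrm f}$ is unique up to a scalar, and $\pi^\vee$ is a twist of $\pi$. So the Petersson product of two algebraic vectors lies in $\Qb\langle F,F\rangle$.
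\end{proof}

\section{Rationality results for Eisenstein classes}

We take $K,\alpha,\varphi$ from Lemma \ref{bessel}, applied to $\pi$ in case $(A)$ and to $\pi^\vee$ in case $(D)$. Let $\Lambda$ be the Bessel character of the form $\varphi\in\pi$, resp.\ $\bar\varphi\in\pi$. Until \S\ref{sec:concl} we assume:
\begin{equation}\label{hyp}
\text{if $t=\tfrac12$ and $\kappa=1$, then $K$ is split at every prime where $\sigma$ is ramified.}\tag{H}
\end{equation}

Let $\rho=\sigma^\vee\times\theta$, where $\theta$ is the automorphic induction of $\Lambda^{-1}$. The representation $\theta$ is generated by a modular form of weight $r+1<\ell$, so $L(\rho,u)$ is entire.

We use Shimura's theorem \cite{Shi} in the following form. Let $\sigma'$ be generated by a modular form of weight $\ell'<\ell$, cuspidal or not. Let $u\equiv\frac{\ell-\ell'}2\bmod\ZZ$, with $\frac12\le u\le\frac{\ell-\ell'}2$. Then
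\begin{equation}\label{shimura}
L(\sigma\times\sigma',u)\in(2\pi i)^{2u+\ell-1}\langle h,h\rangle\cdot\Qb .
\end{equation}
Moreover, the Petersson product of an algebraic modular form of weight $\ell$ with an algebraic cusp form coming from a twist of $\sigma$ lies in $\Qb\langle h,h\rangle$.

\subsection{The Eisenstein series}

For a classical cusp form $f$ of weight $\ell$, define a $V$-valued $(0,d)$-form on $\cH$ by
\[
\omega(f)=\begin{cases}f(\tau)\,x_1^{q+r}y_1^q&(D),\\[2pt]
\overline{f(\tau)}\;Y_{22}^{-k}\,(Yx)_2^{q+r}\,({}^tYy)_2^q\;d\bar Z_{22}\wedge d\bar Z_{12}\wedge d\bar Z_{21}&(A).\end{cases}
\]
It is $\db$-closed: in case $(A)$, its coefficient involves neither $Z_{11}$ nor $\bar Z_{11}$.

We have $Y(gZ)=(\mu_1^*)^{-1}Y\mu_1^{-1}$, and the same formula holds for ${}^tY$ and $\mu_2$. From this one checks the following.
\begin{itemize}
\item The form $\omega(f)$ is $N(\RR)$-invariant.
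\item We have $\omega(f)|\gamma=\omega(f|_\ell\gamma)$ for $\gamma\in\SL_2(\RR)$. In case $(A)$ this uses $2q+r+4-k=\ell$.
\item The element $m_1(\zeta)$ acts by $|\zeta|^{3+2t}(\zeta/|\zeta|)^{e_1}$, and the centre of $U(1,1)$ acts by $\zeta^{e_0}$. Here $(e_1,e_0)=(r-\ell,-\ell)$ in case $(D)$, and $(e_1,e_0)=(-k,r-k)$ in case $(A)$.
\end{itemize}

Choose a Hecke character $\chi_0$ of $K$ which extends $\chi_\sigma$ and has infinity type $(\zeta/|\zeta|)^{e_0}$. Define $\chi_1$ by $\chi_1(\bar\zeta)\chi_0(\zeta)\Lambda(\zeta)=1$. Its infinity type is then $(\zeta/|\zeta|)^{e_1}$. Let $I(u)$ be the normalised induction from $P(\Ad)$ of $\Delta^u\otimes(\chi_1\boxtimes\chi_0\sigma)$.

A vector $\Phi$ in the finite part of $I(t)$ determines a family of cusp forms $\Phi(g)$, indexed by $g\in\tG(\Af)$. The forms $\omega(\Phi(g))$ together give a form $\omega(\Phi)$ on $\cH\times\tG(\Af)$, whose components lie in $I(t)$. We call a family \emph{algebraic} if all its members are algebraic. Let $E=E(\Phi)$ be the value at $u=t$ of the continuation of
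\[
\sum_{\gamma\in P(\QQ)^+\backslash\tG(\QQ)^+}\bigl(\Delta^{u-t}\omega(\Phi)\bigr)\big|\gamma .
\]
Let $S$ be a large finite set of places, containing $\infty$, outside which all data are unramified.

\subsection{The constant term}

\begin{proposition}\label{const}
All Eisenstein series attached to $I(u)$ are holomorphic at $u=t$, and $\db E=0$. If $\Phi$ is algebraic, then the constant term $E_P$ equals $\omega(\Phi^\sharp)$, for an algebraic family $\Phi^\sharp$ of cusp forms coming from twists of $\sigma$.
\end{proposition}

\begin{proof}
\emph{Holomorphy.} For $t=0$ this is holomorphy on the unitary axis. For $t>0$ it suffices to treat the intertwining operator $M(u)$ \cite[IV.1]{MW}. Its factors at $S$ are holomorphic for $\operatorname{Re}u>0$, because $\sigma$ is tempered. The remaining factor is
\[
\frac{L^S(\rho,u)\,L^S(\kappa^{-1},2u)}{L^S(\rho,u+1)\,L^S(\kappa^{-1},2u+1)} .
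\]
This can have a pole at $t$ only if $t=\frac12$ and $\kappa=1$, and the pole is then at most simple.

In that case $\rho$ is self-dual. By Tunnell and Saito \cite{Tun,Sai}, its root number is $(-1)^e$, where $e$ is the number of places at which $\sigma$ has no $(K^\times,\Lambda^{-1})$-equivariant functional. By \eqref{hyp}, at each finite place either $K$ is split or $\sigma$ is a principal series, so the functional exists. At infinity it does not exist, since $r<\ell$. Thus $L(\rho,\frac12)=0$, which cancels the pole.

The Eisenstein map on $I(t)$ is therefore equivariant, and so $\db E=0$.

\emph{Shape of the constant term.} The value of $\omega(f)$ at $i1_2$ is an extreme weight vector for $U(2)\times U(2)$. In case $(A)$ this holds because $d\bar Z_{jl}$ transforms like $y_jx_l$. It generates the type $\operatorname{Sym}^{q'+r}\boxtimes\operatorname{Sym}^{q'}$, twisted by a character, where $q'=q$ in case $(D)$ and $q'=q+1$ in case $(A)$.

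Consider the weight vectors of this type on which $m_1(U(1))$ acts by the correct character. Their $SO(2)$-weights are $\ell-2j$ for $0\le j\le q'$, up to a common sign. Since $q'<\ell$, only $j=0$ occurs in $\sigma_\infty$. By Frobenius reciprocity, the type has multiplicity one in $I_\infty(u)$. The same holds for the target of $M_\infty(u)$, which is $I_\infty(-u)$. Hence
\[
E_P=\omega(\Phi)+\Delta^{-2t}\omega(\Phi')
\]
for some family $\Phi'$ coming from a twist of $\sigma$. This form is $\db$-closed, and $\partial\Delta/\partial\bar Z_{11}\neq0$. So $\Phi'=0$ if $t>0$.

\emph{The case $t=0$.} Here $\kappa$ is odd. Let $N_v(u)$ be the normalised local intertwining operators. They are holomorphic at $0$ and satisfy the usual functional equation \cite[Theorem 7.9]{Sha}. By the functional equations of the two $L$-functions we have, up to a root of unity,
\[
M(0)=\frac{L(\rho^\vee,1)\,L(\kappa,1)}{L(\rho,1)\,L(\kappa^{-1},1)}\ \bigotimes_vN_v(0).
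\]
The ratio is algebraic, by \eqref{shimura} and \eqref{ineq}. At a finite place the matrix entries of $N_p(u)$ lie in $\Qb(p^{-u})$, so $N_p(0)$ is defined over $\Qb$. Finally, $N_\infty(0)$ is an endomorphism of $I_\infty(0)$ with square $\pm1$. It therefore acts on our multiplicity-one type by a root of unity. Thus $\Phi'$ is algebraic.
\end{proof}

\subsection{Interior cohomology}

\begin{lemma}\label{interior}
The eigenvalues of $E$ for the Hecke operators away from $S$ do not occur in $H^d_!(\tX,\cV)$.
\end{lemma}

\begin{proof}
Suppose they do. By \S\ref{sec:coh}(2) and restriction, we obtain a discrete automorphic representation of $U(2,2)$ whose base change is
\[
\chi_1|\cdot|_K^t\ \boxplus\ \Sigma\ \boxplus\ (\chi_1^c)^{-1}|\cdot|_K^{-t}.
\]
Here $\Sigma$ is a unitary twist of the base change of $\sigma$. Up to a common shift and a sign, the infinitesimal character is $(c,\frac r2+t,\frac r2-t,-c)$. The outer entries come from $\Sigma$.

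By \cite{Mok}, the parameter is a sum of \emph{distinct} terms $\Pi_j\boxtimes S_{d_j}$, with $\Pi_j$ unitary, cuspidal and conjugate self-dual. By Jacquet--Shalika \cite{JS} we may compare cuspidal supports.

If $t=0$, the character $\chi_1$ must be conjugate self-dual. It then occurs twice, which is not allowed.

If $t\ge1$, the only possibility is $t=1$ and a term $\chi_1\boxtimes S_3$. Then $\chi_1$ is a constituent of $\Sigma$, contradicting $c>\frac r2$.

If $t=\frac12$, the parameter is $\chi_1\boxtimes S_2\boxplus\Sigma$, and the infinitesimal character is regular by \eqref{ineq}. From $\lambda$ we see that $V$ is the term of degree $4$ in case $(D)$, or degree $1$ in case $(A)$, of a dual BGG complex. So the archimedean component has Lie algebra cohomology of Hodge type $(4,0)$ or $(1,3)$, up to conjugation \cite{Zuc}.

By \cite{AMR} the archimedean packet is the Adams--Johnson packet. It consists of the four modules $A_{\mathfrak q}$ whose Levi subgroup has blocks of sizes $1,2,1$, in this order. By \cite{VZ} their sets of Hodge types are
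\[
\{(3,0),(4,1)\},\qquad\{(0,3),(1,4)\},\qquad\{(2,2)\},\qquad\{(2,2)\}.
\]
The required types do not appear, which is a contradiction.
\end{proof}

\subsection{Rationality}

\begin{theorem}\label{rational}
Let $\Phi$ be algebraic. In case $(D)$, the modular form $E$ is algebraic. In case $(A)$, the class of $E/\langle h,h\rangle$ in $H^3(\tX,\cV)$ is defined over $\Qb$.
\end{theorem}

\begin{proof}[Proof in case $(D)$]
Consider the generalised Hecke eigenspace containing $E$. On it, the map taking a form to its constant term along $P$ is defined over $\Qb$, since it selects some of the Fourier coefficients. Its kernel consists of cusp forms, so it is injective by Lemma \ref{interior}. The image of $E$ is algebraic by Proposition \ref{const}. Hence $E$ is algebraic.
\end{proof}

\begin{proof}[Proof in case $(A)$]
Let $\xi$ be a $\Qb$-rational linear form on $H^3(\tX,\cV)$. We must show that $\xi(E)\in\Qb\langle h,h\rangle$.

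\emph{Step 1: passing to the boundary.} By Lemma \ref{interior}, some Hecke operator with algebraic coefficients fixes $E$ and kills $H^3_!$. So we may assume that $\xi$ vanishes on $H_!^3$.

Let $\cV'=\cV^\vee\otimes\Omega^4(\log\partial)$. On each connected component this is the bundle of weight $V(\ell,q)$. By Serre duality, $\xi$ is a class in $H^1(\cV'(-\partial))$ whose image in $H^1(\cV')$ is zero. It is therefore the coboundary of an algebraic section $\beta\in H^0(\partial,\cV'|_\partial)$.

Glue local holomorphic lifts of $\beta$ by a partition of unity, to get a smooth section $\tilde\beta$ of $\cV'$ on $\tX(\CC)$. Then $\db\tilde\beta$ is a smooth form with values in $\cV'(-\partial)$. It is rapidly decreasing, and it represents $\xi$. Thus $\xi(E)=\int\db\tilde\beta\wedge E$, where we suppress the contraction and the factor $dZ$.

\emph{Step 2: truncation.} Let $\psi$ be a smooth increasing function, equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$. For large $C$ put
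\[
E_C=\sum_{\gamma\in P(\QQ)^+\backslash\tG(\QQ)^+}\bigl(\psi(\Delta/C)\,E_P\bigr)\big|\gamma .
\]
The constant terms of $E$ along the other standard proper parabolics vanish. So $E-E_C$ is an average of Arthur truncations of $E$, and is rapidly decreasing \cite[Lemma 1.4]{Art}. The form $\db E_C$ is a pseudo-Eisenstein series with cuspidal data, so it is rapidly decreasing too.

Stokes' theorem gives $\int\db\tilde\beta\wedge(E-E_C)=\int\tilde\beta\wedge\db E_C$. Also $\int\db\tilde\beta\wedge E_C\to0$ as $C\to\infty$, by dominated convergence. Unfolding $\db E_C$, we find that $\xi(E)$ is a finite sum of terms
\begin{equation}\label{limit}
\lim_{C\to\infty}\int_{\Gamma\backslash\cH}\tilde\beta\wedge\db\psi(\Delta/C)\wedge\omega(f).
\end{equation}
Here $\Gamma$ is an arithmetic subgroup of $P$, and $f$ is a member of $\Phi^\sharp$.

\emph{Step 3: the limit.} Let $Y_{11}\to\infty$ with $(\tau,Z_{12},Z_{21})$ fixed. Then $\tilde\beta$ tends to the restriction of $\beta$ to a boundary stratum, which is an abelian scheme over a modular curve.

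We may pass to this limit under the integral sign. To see this, use a fundamental domain for $\Gamma$, and treat each cusp of the modular curve in its own coordinate. The part where $Y_{22}\le\Delta$ lies in finitely many Siegel sets, and $\tilde\beta$ is bounded there. Where $1\le\Delta\le Y_{22}$, the section $\tilde\beta$ grows at most polynomially in $Y_{22}$. Meanwhile $f$ decays exponentially.

The restriction of $\beta$ is a holomorphic function of $(\tau,Z_{12},Z_{21})$, invariant under $\Gamma$. The group $\Gamma\cap N$ acts on $(Z_{12},Z_{21})\in\CC^2$ through a lattice of translations, and unipotently on the values. So $\beta$ has polynomial growth in these two variables, and is a polynomial in them. The translations $(u,\bar u)$ act trivially on the values, so this polynomial is periodic, and hence constant. Its value is then fixed by $N$. Thus
\[
\beta=\beta_0(\tau)\,x_1^{q+r}y_1^q,
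\]
where $\beta_0$ is a modular form of weight $\ell$. It is algebraic by \S\ref{sec:coh}.

We now evaluate \eqref{limit}. The integral of $\partial\psi(\Delta/C)/\partial\bar Z_{11}$ over $Z_{11}$ is algebraic. The contraction of $x_1^{q+r}y_1^q$ with $(Yx)_2^{q+r}({}^tYy)_2^q$ is a rational multiple of $Y_{22}^{2q+r}$. The fibre of the abelian scheme has volume an algebraic multiple of $Y_{22}^2$. Since $2q+r+2-k=\ell-2$, the limit is an algebraic multiple of $\langle\beta_0,f\rangle$. This lies in $\Qb\langle h,h\rangle$.
\end{proof}

\section{Furusawa's zeta integral}

\subsection{Eulerian factorisation}

Let $\eta=\diag(A,(A^*)^{-1})$, where $A=\left(\begin{smallmatrix}1&0\\ \alpha&1\end{smallmatrix}\right)$. For a section $\Psi_u\in I(u)$, let $W_{\Psi_u}$ be its Whittaker coefficient along $\GL_2\subset M$. We take it with respect to the additive character inverse to the one defining the Bessel function.

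\begin{theorem}[Furusawa \cite{Fur}; see also {\cite[\S2]{PS} and \cite[\S2.1]{Liu}}]\label{furusawa}
For $\phi\in\pi$ and $\operatorname{Re}u\gg0$,
\[
\int_{\Ad^\times G(\QQ)\backslash G(\Ad)}E(g,\Psi_u)\,\phi(g)\,dg=\int_{R(\Ad)\backslash G(\Ad)}W_{\Psi_u}(\eta g)\,B_\phi(g)\,dg .
\]
The right-hand side is Eulerian. For normalised unramified data, its factor at almost every prime $p$ is
\[
\frac{L_p(\pi^\vee\times\sigma^\vee,u+\frac12)}{L_p(\rho,u+1)\,L_p(\kappa^{-1},2u+1)} .
\]
\end{theorem}

We enlarge $S$ so that this formula holds outside $S$.

\subsection{Expression for the pairing}

Let $\omega_0$ be the form $\omega(f)$ for the function $f=\ee(\tau)$, and define
\begin{equation}\label{Zinf}
Z_\infty(u)=\int_{Y>0}\bigl[\,Q\,\ee(\tr TZ),\ \cD(\omega_0|\eta)\,\bigr]\Bigl(\frac{\det Y}{\tr TY}\Bigr)^{u-t}dY .
\end{equation}
Here $Y$ runs over real symmetric matrices, and $[\varphi,\cD E]\,dX\,dY$ denotes the integrand of $\cP(E,\varphi)$. We shall see in \S\ref{sec:arch} that \eqref{Zinf} converges absolutely for $\operatorname{Re}u>t-\frac12$.

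\begin{proposition}\label{factor}
There is an algebraic $\Phi$ such that
\[
\cP(E(\Phi),\varphi)\sim Z_\infty(t)\cdot\frac{L^S(\pi^\vee\times\sigma^\vee,s)}{L^S(\rho,t+1)\,L^S(\kappa^{-1},2t+1)} .
\]
\end{proposition}

\begin{proof}
The function $\Psi(g)=\cD(\omega(\Phi)|g)(i1_2)$ is obtained from $\omega(\Phi)$ by the action of the enveloping algebra. So its components lie in $I(t)$. By Proposition \ref{const}, $\cD E$ is the restriction to $G$ of the value at $u=t$ of the Eisenstein series of $\Psi_u=\Delta^{u-t}\Psi$. Thus $\cP(E,\varphi)$ is the value at $u=t$ of a finite sum of the integrals in Theorem \ref{furusawa}, up to a non-zero algebraic factor.

Outside $S$ we take $\Phi$ to be the normalised spherical vector. Let $p\in S$ be finite. The stabiliser in $G$ of the coset $P\eta$ is generated by $R$ and the elements $\diag(x,x,1,1)$. It has codimension $5=\dim P\backslash\tG$, so $P(\QQ_p)\eta G(\QQ_p)$ is open. Conjugation by $\eta$ sends $\diag(x,x,1,1)$ to the product of $m_1(x)$ and $\diag(x,1)\in\GL_2$.

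Take the vector of $\sigma_p$ whose Kirillov function is the characteristic function of $1+p^e\ZZ_p$, for large $e$. Let $U_p$ be a sufficiently small compact open subgroup of $G(\QQ_p)$. Let $\Phi_p$ be supported on $P(\QQ_p)\eta U_p$, and equal to this vector on $\eta U_p$.

With this choice $\Phi$ is algebraic. Modulo $R(\QQ_p)$, the local integrand is supported on a small neighbourhood of $1$, and it is constant there. So the integral at $p$ evaluates the Bessel function at $1$, and multiplies it by $\Delta_p(\eta)^{u-t}$ and a non-zero algebraic constant.

By Lemma \ref{bessel}, the remaining archimedean integral is a $\Qb^\times$-multiple of \eqref{Zinf}. Now continue analytically to $u=t$.
\end{proof}

\section{Archimedean zeta integrals}\label{sec:arch}

\subsection{Highest weight vectors}

Put $\tau_\alpha={}^tvZ\bar v$, and
\[
(l,l')=\begin{cases}(x_1-\bar\alpha x_2,\ y_1-\alpha y_2)&(D),\\ ({}^tvZx,\ {}^t\bar v\,{}^tZy)&(A).\end{cases}
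\]
For $0\le e\le n$, consider the rational function $g_e=\tau_\alpha^{-k-e}\,l^{q+r}\,l'^{\,q}$, of weight $V(k+e,q)$.

\begin{proposition}\label{hw}
The function $\cD_0g_0$ is a $\Qb^\times$-multiple of $\Box^qg_n|_\fh$.
\end{proposition}

\begin{proof}
The linear functions of $(Zx,x)$ form a four-dimensional representation of $\mathfrak{sl}_4$, and those of $(y,{}^tZy)$ form its dual. The $2\times2$ minors of $\binom Z{1_2}$ span the exterior square $\mathbf V$, which contains $z$ and $\tau_\alpha$. Up to sign, $\tau_\alpha$ is the wedge product of ${}^tvZx$ and $x_1-\bar\alpha x_2$. The plane $L$ spanned by these two functions contains $l$, and is annihilated by $l'$.

So $l$, $\tau_\alpha$ and $l'$ are highest weight vectors for one Borel subalgebra $\mathfrak b$. Hence $g_e$ is a highest weight vector, and its weight plus the half-sum of the positive roots is $(\lambda_1-e,\lambda_2,\lambda_3)$.

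Since $\alpha\ne\bar\alpha$, the plane $L$ is non-degenerate for the symplectic form. Therefore $\mathfrak b\cap\mathfrak{sp}_4$ is a Borel subalgebra $\mathfrak b_0$ of $\mathfrak{sp}(L)\times\mathfrak{sp}(L^\perp)$. Counting dimensions gives $\mathfrak{sl}_4=\mathfrak{sp}_4+\mathfrak b$.

\emph{Proportionality.} The algebra $\mathfrak b_0$ kills $\tau_\alpha$. So $\cD_0g_0$ and $\Box^qg_n|_\fh$ are $\mathfrak b_0$-eigenvectors of weight $W$ with the same eigenvalue, and the second is non-zero. Their ratio is a $\mathfrak b_0$-invariant rational function on the flag variety of $\Sp_4$.

This flag variety has an open $\SL_2\times\SL_2$-orbit, whose stabiliser is a diagonal Borel subgroup. That subgroup has an open orbit on $\mathbf P^1\times\mathbf P^1$. Hence $\mathfrak b_0$ has an open orbit on the flag variety, and the ratio is a constant. It is algebraic, since both functions have algebraic coefficients.

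\emph{Non-vanishing.} Let $1\le e\le n$ and $\lambda'=(\lambda_1-e,\lambda_2,\lambda_3)$. Multiplication maps $\mathbf V\otimes U(\mathfrak{sl}_4)g_e$ equivariantly to functions of weight $V(k+e-1,q)$.

The source is a quotient of a module filtered by Verma modules with parameters $\lambda'\pm\epsilon_j$, for $1\le j\le3$, where $\epsilon_j$ is the standard basis. The Verma submodule with parameter $\lambda'+\epsilon_1$ is generated by $\tau_\alpha\otimes g_e$, which maps to $g_{e-1}$. The other five have Casimir eigenvalues different from that of the target, because $\lambda_1'\notin\{0,\pm\lambda_2,\pm\lambda_3\}$. Indeed, $|\lambda_1'|>\lambda_2>\lambda_3\ge0$ in case $(D)$, and $\lambda_2>\lambda_1'\ge a+\frac12>\lambda_3\ge0$ in case $(A)$.

The image is therefore generated by $g_{e-1}$. In particular
\[
zg_e\in U(\mathfrak{sl}_4)g_{e-1}=U(\mathfrak{sp}_4)g_{e-1}.
\]
Multiplication by $z$ commutes with $\mathfrak{sp}_4$, so by induction $z^ng_n\in U(\mathfrak{sp}_4)g_0$. But $\cD_0(z^ng_n)=\Box^qg_n|_\fh\ne0$. Hence $\cD_0g_0\neq0$.
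\end{proof}

\subsection{Evaluation}

\begin{proposition}\label{arch}
The integral \eqref{Zinf} converges absolutely for $\operatorname{Re}u>t-\frac12$, and
\[
Z_\infty(t)\sim\begin{cases}(2\pi i)^{4-k_1-k_2}&(D),\\ (2\pi i)^{2-\ell}&(A).\end{cases}
\]
\end{proposition}

\begin{proof}
For real symmetric $Y$ and $\nu=\beta_1+2\beta_2+3$, we have
\begin{equation}\label{gamma}
\int_{Y>0}e^{-4\pi\tr TY}(\tr TY)^{\beta_1}(\det Y)^{\beta_2}dY=\frac{\pi\,\Gamma(\nu)\,(4\pi)^{-\nu}}{4^{\beta_2+1}(\beta_2+1)\,(\det T)^{\beta_2+3/2}} .
\end{equation}
The integral converges absolutely when $\operatorname{Re}\nu>0$ and $\operatorname{Re}\beta_2>-1$. To see this, reduce to $T=1_2$ and write $Y=\frac y2\left(\begin{smallmatrix}1+\xi_1&\xi_2\\ \xi_2&1-\xi_1\end{smallmatrix}\right)$, with $\xi$ in the unit disc.

\emph{Case $(D)$.} Here $\omega_0|\eta=\ee(\tau_\alpha)\,l^{q+r}l'^{\,q}$, and $l,l'$ do not depend on $Z$. Since $\cD_0$ is homogeneous with constant coefficients, there is a polynomial $Q'$ such that
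\[
\cD_0\bigl(f(\tau_\alpha)\,l^{q+r}l'^{\,q}\bigr)=f^{(n)}(\tr TZ)\,Q'
\]
for every $f$. Taking $f(\tau)=\tau^{-k}$, Proposition \ref{hw} gives $Q'\sim Q$. Hence $\cD(\omega_0|\eta)\sim Q\,\ee(\tr TZ)$.

The invariant square norm of $Q\in W(k_1,r)$ at $Z$ is $(\det Y)^{k_2}(\tr TY)^r$. So $Z_\infty(t)$ is a $\Qb^\times$-multiple of \eqref{gamma}, with $\beta_2=k_2-3\ge0$ and $\nu=k_1+k_2-3$.

\emph{Case $(A)$.} Up to a factor in $\Qb^\times$, the coefficient of $\omega_0|\eta$ is $\overline{\ee(\tau_\alpha)}\,g_0(Z-Z^*)$. The $(0,3)$-form in $\omega_0|\eta$ restricts on $\fh$ to a $\Qb^\times$-multiple of $d\bar Z$. The operator $\cD_0$ differentiates only in $Z$, and it commutes with translation by symmetric matrices. By Proposition \ref{hw},
\[
\cD(\omega_0|\eta)\sim(2\pi i)^{-n}\,\overline{\ee(\tr TZ)}\,(\tr TY)^{-k-n}(\det Y)^q\,({}^tvYx)^r\,d\bar Z .
\]
The contraction of $Q$ with $({}^tvYx)^r$ is a non-zero rational multiple of $(\tr TY)^r$. So $Z_\infty(t)$ is a $\Qb^\times$-multiple of $(2\pi i)^{-n}$ times \eqref{gamma}, with $\beta_2=q\ge0$ and $\nu=\ell-1-n\ge1$.

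In both cases, replacing $t$ by $u$ adds $u-t$ to $\beta_2$ and to $\nu$. This gives the range of convergence.
\end{proof}

\section{Conclusions}\label{sec:concl}

\begin{proof}[Proof of Theorem \ref{main}]
The stated periods are unchanged modulo $\Qb^\times$ when $\pi$ or $\sigma$ is twisted. This gives the last requirement of the conjecture on $\Omega$, and it allows us to interchange $(\pi,\sigma)$ and $(\pi^\vee,\sigma^\vee)$. Note that $4j-m$ equals $4s+2\ell-2$ in case $(A)$, and $4s+k_1+k_2+\ell-4$ in case $(D)$.

\emph{The case $s\ge\frac12$, assuming \eqref{hyp}.} By \eqref{ineq}, formula \eqref{shimura} applies to $L(\rho,t+1)$, and this value is non-zero since $t+1\ge1$. Also $\kappa(-1)=(-1)^{2t+1}$. Hence
\[
L^S(\rho,t+1)\,L^S(\kappa^{-1},2t+1)\sim(2\pi i)^{4s+\ell}\langle h,h\rangle .
\]
By Proposition \ref{pairing} and Theorem \ref{rational}, $\cP(E,\varphi)$ lies in $\Qb\langle h,h\rangle$ in case $(A)$, and in $\Qb\langle F,F\rangle$ in case $(D)$. Propositions \ref{factor} and \ref{arch} now give
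\[
L^S(\pi^\vee\times\sigma^\vee,s)\in\begin{cases}(2\pi i)^{4s+2\ell-2}\langle h,h\rangle^2\cdot\Qb&(A),\\ (2\pi i)^{4s+k_1+k_2+\ell-4}\langle F,F\rangle\langle h,h\rangle\cdot\Qb&(D).\end{cases}
\]

It remains to restore the Euler factors at $S$. The representations $\pi_p$ and $\sigma_p$ are defined over $\Qb$, so their cuspidal supports are too. Hence their Langlands parameters have algebraic Frobenius eigenvalues. The local factors have no pole at $s\ge\frac12$, since $\sigma_p$ is tempered and the transfer of $\pi_p$ is unitary and generic. So their values at $s$ lie in $\Qb^\times$.

\emph{Removing \eqref{hyp}.} The hypothesis is empty unless $s=1$ and $\kappa=1$. In that case choose a Dirichlet character $\chi$ with $\chi^2\ne1$. The theorem is already known for $L(\pi\times(\sigma\otimes\chi),1)$, and this value is non-zero by Shahidi's theorem on non-vanishing at $s=1$. So it suffices to show that
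\[
L(\pi\times\sigma,1)\big/L(\pi\times(\sigma\otimes\chi),1)\in\Qb .
\]
This ratio depends only on the global packet of $\pi$.

If $\pi$ is of Yoshida type, each $L$-function is a product of two $L$-functions for $\GL_2\times\GL_2$. The claim then follows from \eqref{shimura}.

If $\pi$ is of general type, every member of its packet is automorphic \cite{GT}. So we may assume that $\pi$ is generic at the primes where $\sigma$ is ramified, without changing $\pi_\infty$. Lemma \ref{bessel} then provides a field $K$ satisfying \eqref{hyp}. The first part of the proof applies to both numerator and denominator, and the claim follows.

\emph{The case $s<\frac12$.} We use the functional equation for $\GL_4\times\GL_2$. Its $\varepsilon$-factor is algebraic at $s$. The archimedean factor is a product of four functions $\Gamma_{\CC}$, evaluated at positive integers both for $s$ and for $1-s$. Therefore
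\[
L(\pi\times\sigma,s)\sim(2\pi i)^{8s-4}L(\pi^\vee\times\sigma^\vee,1-s).
\]
Since $(8s-4)+4(1-s)=4s$, the result at $1-s$ gives the result at $s$.
\end{proof}

\end{document}
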